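\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\oo}{\mathcal O}
\newcommand{\ff}{\mathcal F}
\newcommand{\db}{\bar\partial}
\newcommand{\MG}{M^{G}}
\newcommand{\MU}{M^{U}}
\newcommand{\Mt}{\widetilde M}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Quot}{Quot}

\title[Gieseker compactifications on almost-complex fourfolds]{Gieseker compactifications of instanton moduli spaces on almost-complex fourfolds}
\author{Claude}
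\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We carry Voisin's construction of almost-complex Hilbert schemes over to higher rank. If $X$ is an almost-complex compact fourfold and $E$ is a Hermitian bundle whose first Chern class is prime to its rank, we compactify the moduli space of instantons on $E$ by torsion-free sheaves. The compactification defines a complex cobordism class and carries a universal class in $K$-theory. This gives a definition of $K$-theoretic Donaldson invariants and of virtual Euler characteristics for fourfolds which need not be complex.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The purpose of this article is to construct the Gieseker compactification of the moduli space of instantons when the underlying fourfold is only almost-complex.

\medskip
On a smooth projective surface, irreducible instantons correspond to stable bundles \cite{Do85}, and their moduli space has two compactifications. Uhlenbeck's records the points where the curvature concentrates. Gieseker's adds torsion-free sheaves, and maps onto the first one \cite{Li}, \cite{Mo}. In rank one this map is the Hilbert--Chow morphism $X^{[n]}\to S^nX$. It is the Gieseker space which has a virtual tangent bundle, and therefore Chern numbers. These include the virtual Euler characteristics of Vafa--Witten theory \cite{VW}, \cite{GK}, and they are organized into a cobordism class \cite{Sh}. The holomorphic Euler characteristics of its determinant line bundles are the $K$-theoretic Donaldson invariants \cite{GNY}.

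\medskip
Voisin \cite{Vo} constructed $X^{[n]}$, with a stable almost-complex structure, for every almost-complex compact fourfold. Grivaux computed its Betti numbers, defined its Nakajima operators and tautological bundles \cite{Gr1}, and proved that its cobordism class depends only on that of $X$ \cite{Gr2}. In higher rank, the Uhlenbeck space suffices to define Donaldson's polynomials by counting dimensions, but this method does not give Chern numbers. G\"ottsche, Nakajima and Yoshioka \cite[\S1.3]{GNY} raised the problem of defining their invariants for differentiable fourfolds, and identified the difficulty: there is no Gieseker space, and no known fundamental class in $K$-theory. Path integral predictions for almost-complex fourfolds are given in \cite{KMMTZ}. We solve this problem for almost-complex fourfolds in the coprime case, in every rank.

\medskip
Let $(X,J)$ be a connected almost-complex compact fourfold and $E$ a Hermitian bundle of rank $r\ge2$. We assume throughout that $c_1(E)$ takes a value prime to $r$ on some class of $H_2(X,\Z)$, and we put
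\[
\kappa=c_2(E)-\frac{r-1}{2r}\,c_1(E)^2,\qquad d=2r\kappa-(r^2-1)\,\frac{\chi(X)+\sigma(X)}4 .
\]
A metric is called \emph{generic} if no class $\xi=rc-s\,c_1(E)$, with $c\in H^2(X,\Z)$, $0<s<r$ and $-\xi^2\le r^3\kappa/2$, is represented by an anti-self-dual harmonic form. These classes are not torsion. Hence genericity is a $C^0$-open condition, generic metrics are dense if $b^+\ge1$, and they form a path-connected set if $b^+\ge2$ \cite[\S4.3]{DK}.

Following Voisin's idea, we let the almost-Hermitian structure depend on the instanton, so that it is K\"ahler near the points where the curvature concentrates. This gives an Uhlenbeck space $\MU$ and a Gieseker space $\MG$. Let $\Quot(r,n)$ be the projective variety of submodules of colength $n$ of $\oo^{\,r}_{\C^2,0}$.

\bigskip
\noindent\textbf{Theorem 1.} \emph{Let $g$ be a generic metric compatible with $J$.}
\begin{enumerate}
\item[(i)] \emph{The space $\MG$ is compact and Hausdorff. It maps continuously onto $\MU$, and the fibre over an ideal connection $(A,\sum n_xx)$ is $\prod_x\Quot(r,n_x)$.}
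\item[(ii)] \emph{It is the zero set of a continuous map $T\to\R^N\times W$, where $W$ is a complex vector space and $T$ is a topological manifold. The tangent microbundle of $T$ is isomorphic to $\mathcal V\oplus\R^N$, with $\mathcal V$ a complex vector bundle of rank $d+\dim_\C W$.}
\end{enumerate}

\bigskip
A small perturbation then turns $\MG$ into a closed differentiable manifold $\Mt$ of dimension $2d$, with a stable almost-complex structure. The universal sheaf defines a class $\EE$ in the $K$-theory of $\Mt\times X$, twisted by $r$-th roots of unity. In particular $\ch(\EE)$ is a rational cohomology class.

\bigskip
\noindent\textbf{Theorem 2.} \emph{If $b^+(X)\ge2$, the class $[\Mt]\in\Omega^U_{2d}$ depends only on $E$ and on the homotopy class of $J$. So does the integral over $\Mt$ of any polynomial in the classes $c_i(\Mt)$ and $\ch_i(\EE)/\gamma$, $\gamma\in H_*(X,\mathbb Q)$. If $b^+(X)=1$, they depend only on $E$ and on the path component of $(J,g)$ among generic pairs.}

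\emph{In particular, the virtual Euler characteristic and the $K$-theoretic Donaldson invariants}
\[
\int_{\Mt}c_d(\Mt),\qquad \int_{\Mt}e^{c_1(\mathcal L(x))}\td(\Mt)
\]
\emph{are well defined integers. Here $\mathcal L(x)$ is the determinant line bundle attached to any $x\in K(X)$ with $\chi(E\otimes x)=0$.}

\bigskip
The last result compares these numbers with the known ones. Put $\mu(\gamma)=\frac1{2r}\,c_2(\EE^\vee\otimes\EE)/\gamma$.

\bigskip
\noindent\textbf{Theorem 3.}
\begin{enumerate}
\item[(i)] \emph{If $X$ is simply connected, $b^+\ge2$ and $r=2$, then $\int_{\Mt}\mu(\Sigma_1)\cdots\mu(\Sigma_d)$ is Donaldson's polynomial in $\Sigma_1,\dots,\Sigma_d\in H_2(X)$, for the orientation given by $J$.}
\item[(ii)] \emph{If $X$ is projective, $\det E$ is holomorphic and $g$ is a generic Hodge metric, one can take for $\MG$ the Gieseker moduli space $\mathfrak M$ of sheaves with fixed determinant. Assume that $\mathfrak M$ is normal and that locally free sheaves with $H^2(\mathcal End_0)=0$ are dense in it. Then the integrals of Theorem 2 are the algebraic virtual ones.}
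\end{enumerate}

\bigskip
The assumption in (ii) holds for a fixed polarization as soon as $c_2$ is large \cite[\S9.3]{HL}. By (i), the invariants of Theorem 2 detect differentiable structures, unlike the cobordism classes of Hilbert schemes.

\medskip
The proofs rest on two points. The first is a factorization of Birkhoff type for holomorphic bundles on a shell in $\C^2$, whose normal form is given explicitly by ADHM data. It yields both compactness and charts in which any number of bubbles may collide. The second is that, modulo complex gauge transformations, the instanton equation fails to be holomorphic only through a compact term containing the Nijenhuis tensor. Freezing this term produces the bundle $\mathcal V$.

Relative integrable structures are due to Voisin, and we use them in the topological manner of \cite{Gr1}. The way a thickened topological moduli space is turned into a cobordism class is modelled on \cite{AMS}. Hermite--Einstein metrics over almost-complex manifolds were studied in \cite{BT}. On K\"ahler surfaces, local sheaf-theoretic limits of bubbling instantons were recently obtained by Zhou \cite{Zh} (see also \cite{Ch}); the compactness step in Proposition \ref{compact} overlaps with that work.

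\medskip
\noindent\textbf{Conventions.} We fix a unitary connection on $\det E$. All bundles have determinant $\det E$, all connections and Cauchy--Riemann operators induce the fixed one on it, and isomorphisms have determinant one. The symbol $F_A$ denotes the trace-free part of the curvature, and $u^\circ$ the trace-free part of a matrix. Thus only projective connections matter. Over a ball we always twist by an $r$-th root of $(\det E)^{-1}$. Sobolev spaces are written $H^l$, and $k=8$.

\section{Sheaves on a ball}

\subsection{Almost-holomorphic sheaves}

\begin{definition}
A \emph{$J$-sheaf} $\ff$ consists of a bundle $E'$ with a Cauchy--Riemann operator (the \emph{hull}), a finite set $S$ near which $J$ and the operator are integrable, and for each $x\in S$ a submodule $\ff_x\subset\oo(E')_x$ of finite colength $n_x>0$. We require $c_2(E')+\sum n_x=c_2(E)$.
\end{definition}

Near $S$, this is a torsion-free coherent sheaf. It is therefore locally the cokernel of an injective holomorphic matrix.

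\begin{definition}
A \emph{continuous family} $(J_p,\ff_p)$ is described, locally in the parameter $p$, by the following data.
\begin{enumerate}
\item[(i)] A finite union $B$ of disjoint balls with $J_p$-holomorphic coordinates, on which $\ff_p$ is the cokernel of an injective holomorphic matrix $\varphi_p$.
\item[(ii)] A Cauchy--Riemann operator on a fixed bundle, giving $\ff_p$ outside a compact subset of the interior of $B$.
\end{enumerate}
These data, the structures $J_p$ and the identifications on the overlap must be continuous in $p$ for the $C^\infty$ topology. The family is \emph{holomorphic} if $J_p$ is constant and the data are holomorphic in $p$. A \emph{convergent sequence} is a family over $\mathbb N\cup\{\infty\}$.
\end{definition}

Sets of isomorphism classes of sheaves are given the topology whose closed sets are those which are stable under limits of convergent sequences.

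\subsection{A factorization lemma}
On $\C^2\setminus\{0\}$ put
\[
w=\frac{\bar z}{|z|^2},\qquad \eta=w_1\db w_2-w_2\db w_1,\qquad \bar R=\bar z_1\partial_{\bar z_1}+\bar z_2\partial_{\bar z_2}.
\]
The form $\eta$ is $\db$-closed and spans the $(0,1)$-forms killed by $\bar R$. Both $w$ and $\eta$ extend smoothly to $\PP^2\setminus\{0\}$ and vanish on the line at infinity $\ell$.

Let $Q=\{\rho_1\le|z|\le\rho_2\}$ be a shell and $l\ge3$. Let $\mathcal A$ be the Banach algebra of matrix functions $u\in H^l(Q)$ with $\bar Ru=0$. For such a function, $\db u=(Du)\eta$ with $D=|z|^2(z_1\partial_{\bar z_2}-z_2\partial_{\bar z_1})$.

Elements of $\mathcal A$ expand as $\sum h_{p,q}/|z|^{2q}$, where $h_{p,q}$ is a harmonic polynomial of bidegree $(p,q)$. On the unit sphere, $D$ maps bidegree $(p,q)$ onto bidegree $(p+1,q-1)$, and multiplies $L^2$ norms by $\sqrt{q(p+1)}$. Let $\Pi$ be the projection on the terms with $q=0$, which are the holomorphic functions of $z$. Let $\Pi'$ be the projection on the terms with $p=0$, which are the holomorphic functions of $w$. There is a partial inverse $G$ of $D$ with
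\[
GD=1-\Pi,\qquad DG=1-\Pi',\qquad \Pi G=0,\qquad G\Pi'=0 .
\]
The operators $\Pi,\Pi',G$ act sphere by sphere, commute with the spherical Laplacian, and are homogeneous under dilations. Hence they are bounded on $\mathcal A$.

The operator $\bar R$ has a right inverse $K$ which is bounded on $H^l(Q)$. To obtain it, extend functions to compactly supported ones on $\C^2\setminus\{0\}$, and apply the Cauchy transform on each line through the origin.

\begin{lemma}\label{birk}
\begin{enumerate}
\item[(i)] Let $c\in\mathcal A$ and $u\in\im\Pi$ be small and trace-free. There is a unique $(\gamma,f)\in\mathcal A\times\im\Pi'$ near $(1,0)$ such that $\det\gamma=1$, $(\Pi\gamma)^\circ=u$, and $\gamma$ transforms $\db+c\eta$ into $\db+f\eta$. This pair is holomorphic in $(c,u)$, and $\tr f=0$. If $c=0$, then $f=0$ and $\gamma^\circ=u$.
\item[(ii)] An integrable operator $\db+a$ on $Q$, with $a$ trace-free and small in $H^k$, is transformed into an operator $\db+f\eta$, $f\in\im\Pi'$, by a matrix $\Psi$ of determinant one. On any smaller shell, $(\Psi,f)$ is of class $H^{k+1}$ and depends continuously, or holomorphically, on parameters if $a$ does. It equals $(1,0)$ for $a=0$. The same holds in the $C^\infty$ topology.
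\end{enumerate}
\end{lemma}

\begin{proof}
(i) The transformation rule reads $D\gamma=\gamma c-f\gamma$. Consider the system
\[
(1-\Pi)\gamma=G(\gamma c-f\gamma),\quad \Pi'(\gamma c-f\gamma)=0,\quad (\Pi\gamma)^\circ=u,\quad \Pi\det\gamma=1 .
\]
Its linearization in $(\gamma,f)$ at $(1,0)$, for $c=0$, is invertible, so the implicit function theorem applies. The first two equations are equivalent to the transformation rule. They give $D\log\det\gamma=-\tr f$. As $\Pi'D=0$, we get $\tr f=0$. Then $\det\gamma$ is holomorphic, and the last equation makes it equal to $1$. The case $c=0$ follows from uniqueness.

(ii) Solve $\Psi_1=1+K(\Psi_1\,a(\bar R))$ by iteration. Then $\bar R\det\Psi_1=0$, and we divide $\Psi_1$ by the $r$-th root of its determinant. It transforms $\db+a$ into $\db+c\eta$, with $c$ trace-free and small in $H^{k-1}$. Integrability says that $\bar Rc=0$. Apply (i) with $u=0$ and put $\Psi=\gamma\Psi_1$. The regularity on smaller shells follows from the elliptic equation $\db\Psi=\Psi a-f\eta\Psi$, since $f$ is holomorphic in $w$.
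\end{proof}

\subsection{Framed sheaves}
Let $M(r,n)$ be the moduli space of torsion-free sheaves on $\PP^2$ of rank $r$ and second Chern class $n$, trivialized along $\ell$. We use the following facts (\cite[Chap.~2]{Na}, \cite[\S3]{NY}). It is a smooth fine moduli space of dimension $2rn$. Its points $v$ are the $GL_n$-orbits of stable quadruples $(C_1,C_2,\mathsf i,\mathsf j)$ with $[C_1,C_2]+\mathsf{ij}=0$. On $\C^2$, the sheaf $\ff_v$ is the cohomology of the complex $\oo^n\to\oo^{2n+r}\to\oo^n$ with maps
\[
(z_1-C_1,\ z_2-C_2,\ \mathsf j)^t\qquad\text{and}\qquad(C_2-z_2,\ z_1-C_1,\ \mathsf i).
\]
The map $\pi$ from $M(r,n)$ to the affine quotient, which is a cone, is proper. The fibre $\pi^{-1}(0)$ over the vertex is $\Quot(r,n)$.

Where $1-w\cdot C=1-w_1C_1-w_2C_2$ has an inverse $\mathsf R$, the sheaf $\ff_v$ is locally free. It has the smooth frame $\epsilon_v=(w_2\mathsf{Ri},-w_1\mathsf{Ri},1)^t$, with dual coframe $(-w_1\mathsf{jR},-w_2\mathsf{jR},1)$. This is checked at once from $w\cdot z=1$. The frame $\epsilon_v$ extends the given trivialization along $\ell$. Applying the coframe to $\db\epsilon_v$, we find that the Cauchy--Riemann operator in this frame is
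\begin{equation}\label{adhm}
\db+f_v\,\eta,\qquad f_v(w)=-\mathsf j\,(1-w\cdot C)^{-2}\,\mathsf i .
\end{equation}
This is the normal form of Lemma \ref{birk}. The function $f_v$ is trace-free, holomorphic in $v$, and zero if $\pi(v)=0$.

Conversely, let $\ff$ be a torsion-free sheaf on a ball, identified on a shell with $\db+f\eta$, where $f$ is holomorphic in $w$. This operator extends integrably to the exterior of the shell in $\PP^2$, and is trivial along $\ell$. Gluing it to $\ff$ gives a point of some $M(r,n)$, which we call the \emph{cap} of $\ff$.

\begin{lemma}\label{cap}
\begin{enumerate}
\item[(i)] If the cap is $v$, then $f=f_v$ and the exterior frame is $\epsilon_v$, on any region $|z|>\rho$ where both are defined.
\item[(ii)] The caps of a continuous (resp.\ holomorphic) family give a continuous (resp.\ holomorphic) map to $M(r,n)$.
\item[(iii)] Let $v_i\in M(r,n)$ be caps such that $f_i\to0$. Assume that, in suitable frames, their Cauchy--Riemann operators tend to the trivial one on compact subsets of $\PP^2\setminus\{0\}$. Then $\pi(v_i)\to0$.
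\end{enumerate}
\end{lemma}

\begin{proof}
(i) Near $\ell$ the two frames differ by a matrix $\gamma$ with $\bar R\gamma=0$, $\gamma|_\ell=1$ and $D\gamma=\gamma f-f_v\gamma$. Expand in homogeneous components for the action of $\C^*$. At the first order where $\gamma-1$ or $f-f_v$ does not vanish, we get $D\gamma_{-q}=(f-f_v)_{2-q}$ with $q>0$. Both sides vanish because $\Pi'D=0$, and $D$ is injective in negative degree. So $\gamma=1$ and $f=f_v$ near $\ell$. We conclude by analytic continuation.

(ii) We first resolve the family by smooth bundles. Take for $\mathcal U_1$ the trivial bundle which is the source of $\varphi_p$ (we may assume that it has the same rank on all the balls). Split $\varphi_p$ smoothly on shells, and extend its target by $\mathcal U_1\oplus\ff_p$ outside the balls. This gives $\varphi_p:\mathcal U_1\to\mathcal U_0$ on $\PP^2$. Cutting off the extension form gives an operator on $\mathcal U_0$ with $\db^2=-\varphi_p\vartheta_p$, where $\vartheta_p$ is a $(0,2)$-form supported in the shells and $\vartheta_p\varphi_p=0$. Then
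\[
(x,y)\mapsto(-\db x+\vartheta_py,\ \varphi_px+\db y)
\]
makes $\Omega^{0,\bullet}(\mathcal U_1[1]\oplus\mathcal U_0)$ an elliptic complex and a fine resolution of $\ff_p$. It depends on $p$ with the regularity of the family.

By Serre's vanishing theorem and semicontinuity, for large $q$ the sheaves $\ff_p$ are $q$-regular near a given $p_0$. The spaces $H^0(\ff_p(q))$ thus form a continuous (resp.\ holomorphic) vector bundle. Evaluation at points where $\ff_{p_0}$ is locally free has the same regularity, and finitely many such points detect all sections. Hence the multiplication maps $H^0(\ff_p(q))\otimes H^0(\oo(q'))\to H^0(\ff_p(q+q'))$ have this regularity too, as does the framing. We get a continuous (resp.\ holomorphic) map to a framed Quot scheme, through its embedding in a Grassmannian. This scheme maps algebraically to $M(r,n)$.

(iii) Let $\ell_w$ be the line $w\cdot z=1$, where $w$ is now a constant. If $\ff_v$ is locally free along $\ell_w$, then $H^0(\ff_v(-1)|_{\ell_w})=\ker(1-w\cdot C)$ (see \cite[II.4.2]{OSS}). For $w$ in a bounded set, these lines stay in a compact subset of $\PP^2\setminus\{0\}$, so $\ff_{v_i}$ is trivial on them for large $i$. Hence the coefficients of $\det(1-w\cdot C)-1$ tend to zero along the sequence. By (i), so do the Taylor coefficients of $f_{v_i}$.

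All these coefficients are homogeneous functions of positive degree on the closed cone $\pi(M(r,n))$. It suffices to see that the vertex is their only common zero. If $f_v=0$, the double dual of $\ff_v$ is trivial by Hartogs' theorem. Then $\mathsf j=0$ and the $C_i$ commute. If moreover $\det(1-w\cdot C)=1$, they are nilpotent, and $\pi(v)=0$.
\end{proof}

\section{The Gieseker space of an almost-complex compact fourfold}

\subsection{Hermite--Einstein metrics}
Let $(J,g)$ be an almost-Hermitian structure. A Cauchy--Riemann operator and a Hermitian metric $h$ determine a unitary connection $A$. The metric is \emph{Hermite--Einstein} if $\Lambda F_A=0$. The connection is anti-self-dual if and only if, in addition, $F_A^{0,2}=0$.

Put $\Box_A=i\Lambda\db_A\partial_A$ on endomorphisms. On functions, $\Box=i\Lambda\db\partial$ is a real elliptic operator without zeroth order term. It satisfies the maximum principle, and the mean value inequality $\sup u\le C(\|u\|_{L^1}+\varepsilon)$ if $u\ge0$ and $\Box u\le\varepsilon$. For two metrics $h$ and $h'=hq$ we have the usual pointwise formulae (cf.\ \cite[Lemma 3.1]{Si}), which do not use integrability:
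\begin{gather}
\Box|u|^2=2\operatorname{Re}\langle\Box_Au,u\rangle-|\nabla u|^2+O(|\Lambda F_A||u|^2),\label{b1}\\
\Box_Aq=q(i\Lambda F_{h'}-i\Lambda F_h)+i\Lambda(\db q\;q^{-1}\partial_Aq),\label{b2}\\
\Box\log\tr q\le|\Lambda F_h|_h+|\Lambda F_{h'}|_{h'}.\label{b3}
\end{gather}
The last term of (\ref{b2}) has trace $-|\db q\,q^{-1/2}|^2$. The interpolation inequality $\|\nabla q\|_{L^{16}}^2\le C\sup|q-1|\,\|q\|_{W^{2,8}}$ allows one to absorb this term. Thus there is a constant $\delta_0>0$, independent of $A$, with the following property:
\begin{equation}\label{small}
\sup|\log q|\le\delta_0\ \text{ and }\ |\Lambda F_{h'}|\le C\quad\Longrightarrow\quad\text{interior $W^{2,8}$ bounds on $q$}.
\end{equation}

We call $\ff$ \emph{stable} if its hull has a Hermite--Einstein metric whose connection $A$ is irreducible. In that case we have two uniqueness properties on the complement of any finite set, because points are removable for bounded solutions and subsolutions.
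\begin{enumerate}
\item[(a)] A bounded trace-free solution of $\Box_Au=0$ is parallel by (\ref{b1}), hence zero. In the same way, holomorphic endomorphisms of the hull are scalars.
\item[(b)] A Hermite--Einstein metric $hq$ with $q$ bounded equals $h$. Indeed $\tr q$ is constant by (\ref{b2}), so $\db q=0$.
\end{enumerate}
To a stable sheaf we attach the measure $m(\ff)=\frac1{8\pi^2}\tr(F_A\wedge F_A)+\sum n_x\delta_x$, of total mass $\kappa$.

\begin{proposition}\label{HE}
Let $(J_i,g_i,\ff_i)\to(J,g,\ff)$, where all the metrics are K\"ahler on a fixed neighbourhood of the singular set $S$ of $\ff$. If $\ff$ is stable, so is $\ff_i$ for large $i$. Moreover $h_i\to h$ smoothly on compact subsets of $X\setminus S$, and $m(\ff_i)\to m(\ff)$. If the operators only converge in $H^k$ away from a neighbourhood of $S$, then $h_i\to h$ in $H^{k+1}_{\rm loc}(X\setminus S)$.
\end{proposition}

\begin{proof}
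\emph{Step 1: approximate solutions.} Let $U$ be a small ball around a point of $S$, and $U_\delta$ the concentric ball of radius $\delta$. By Donaldson's solution of the Dirichlet problem on K\"ahler manifolds with boundary \cite[Theorem 1]{Do92}, the hull of $\ff_i$ has a Hermite--Einstein metric $\tilde h_i$ on $U$ equal to $h$ on $\partial U$.

The generators of $\ff_i$ given by $\varphi_i$ have subharmonic norms, so their $\tilde h_i$-norms are uniformly bounded on $U$. The sheaf $\ff$ contains the product of its hull by the $n$-th power of the maximal ideal. So, on $\partial U_\delta$ and for $i\ge i(\delta)$, each $h$-unit vector is a combination of these generators with coefficients $O(\delta^{-n})$. The function $u_i=\log(\tr(h^{-1}\tilde h_i)/r)\ge0$ is therefore at most $C\log(1/\delta)$ on $\partial U_\delta$. It vanishes on $\partial U$, and $\Box u_i\le o(1)$ on $U\setminus U_\delta$ by (\ref{b3}). Comparison with the Green function gives
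\[
\limsup u_i\le C\delta^2\log(1/\delta)\,|z|^{-2}.
\]
Let $\delta\to0$. Using (\ref{small}), we obtain $\tilde h_i\to h$ smoothly on compact subsets of $U\setminus S$. Patch $\tilde h_i$ with $h$ in a shell. We get metrics $\tilde h_i$ on the hulls over $X$, converging to $h$ off $S$, with $\varepsilon_i=\sup|\Lambda F_{\tilde h_i}|\to0$.

\emph{Step 2: a linear estimate.} Let $A_i$ be unitary connections on the hulls, with $\sup|\Lambda F_{A_i}|\to0$, which converge to $A$ weakly in $W^{1,8}_{\rm loc}(X\setminus S)$. Then, for large $i$ and trace-free $u$,
\begin{equation}\label{lin}
\sup|u|\le C\sup|\Box_{A_i}u| .
\end{equation}
Otherwise take $u_i$ with $\sup|u_i|=1$ and $\Box_{A_i}u_i\to0$. By (\ref{b1}) and the mean value inequality, $\|u_i\|_{L^2}$ is bounded below. A subsequence converges off $S$ to a nonzero bounded solution of $\Box_Au=0$, which contradicts (a).

\emph{Step 3: the continuity method.} For $\sigma$ Hermitian and trace-free, put $\Phi_i(\sigma)=e^{\sigma/2}\,i\Lambda F_{\tilde h_ie^\sigma}\,e^{-\sigma/2}$. Consider the equations
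\[
\Phi_i(\sigma)=(1-s)\Phi_i(0),\qquad 0\le s\le1,\qquad\sup|\sigma|\le\delta_0 .
\]
Any sequence $\sigma_i$ of solutions tends to zero off $S$, by (\ref{small}) and (b). It then tends to zero uniformly, by (\ref{b3}) and the mean value inequality. So for large $i$ no solution reaches the bound $\delta_0$. For fixed $i$, the set of solutions is compact by (\ref{small}).

Let $u$ be the Hermitian part of the variation $\delta(e^{\sigma/2})e^{-\sigma/2}$. The linearized operator at a solution is $2\Box_{A'}u+O(\varepsilon_i|u|)$, where $A'$ is the transformed connection. It has index zero and is injective by (\ref{lin}). Hence the solution $\sigma=0$ at $s=0$ continues to $s=1$. The connection obtained is irreducible by (\ref{lin}), and the convergence follows from elliptic regularity.

Near $S$ the connections are anti-self-dual, so the measures are positive there. Their mass near a point of $S$ is determined by the boundary values of the connection and by the topological type, which is constant in a family. Hence they converge.
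\end{proof}

\begin{remark}\label{der}
Vary the operator by a form $\alpha\in H^k$ which vanishes near $S$. The metric is a smooth function of $\alpha$ by the implicit function theorem. Its derivative $u$ solves $\Box_Au=-i\Lambda(\partial_A\alpha-\db_A\alpha^*)$. For fixed $\alpha$, the corresponding derivatives $u_i$ along the sequence are uniformly bounded by (\ref{lin}). By (a), they converge to $u$ in $H^{k+1}_{\rm loc}(X\setminus S)$.
\end{remark}

\begin{lemma}\label{unique}
Limits as in Proposition \ref{HE} are unique up to isomorphism.
\end{lemma}

\begin{proof}
Suppose that there are two limits. The identifications between the two descriptions of $\ff_i$ are unitary for the Hermite--Einstein metrics. A subsequence therefore converges, off a finite set, to an isomorphism of the two hulls. Around each point of this set, put $\ff_i$ in normal form on a shell, starting from a holomorphic frame of the common hull. By Lemma \ref{cap}(ii), the caps converge to the caps of both limits. So the two submodules coincide.
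\end{proof}

\subsection{Relative K\"ahler structures}
Let $\mathcal P$ be the compact convex set of positive measures of mass $\kappa$ on $X$. The set $Z=\{(m,x):m(\{x\})\ge1\}$ is closed in $\mathcal P\times X$. It plays the role of the incidence set in the construction of the Hilbert scheme.

\begin{definition}
A \emph{relative structure} is a continuous family $(J_t,g_t)$ of generic almost-Hermitian structures, indexed by an open subset of a Euclidean space, together with a continuous map $\tau$ from $\mathcal P$ to this set. We require that each $(m,x)\in Z$ has the following property. For all $t$ near $\tau(m)$, the pair $(J_t,g_t)$ is K\"ahler on a fixed neighbourhood of $x$, with holomorphic coordinates continuous in $t$. A \emph{homotopy} is defined in the same way, with $\mathcal P\times[0,1]$ in place of $\mathcal P$.
\end{definition}

\begin{proposition}\label{rel}
Given a generic pair $(J,g)$, there are relative structures with $g_t$ arbitrarily $C^1$-close to $g$ and $J_t$ arbitrarily $C^0$-close to $J$. Two relative structures lying in the same path component of the space of generic pairs are homotopic, after adding parameters on which $(J_t,g_t)$ does not depend.
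\end{proposition}

\begin{proof}
We use the exponential map of $g$. Let $\phi:X\to X$ be smooth and $\delta$-close to the identity, and let $s\in[0,1]$. We modify any almost-Hermitian pair as follows. At a point $x$, put $c=\phi(x)$ and $y=\exp_c^{-1}(x)$. Read the pair in the chart $\exp_c$, and replace its coefficients at $y$ by its coefficients at $(1-s)y$.

For $s=0$ nothing changes. Where $\phi$ is locally constant, the new pair is flat K\"ahler if $s=1$. If $s<1$, it is there the pull-back of the old pair by a dilation, up to the scale of the metric.

For each $m$, choose such a map $\phi$ which is constant near every $x$ with $(m,x)\in Z$, and whose derivative is bounded by a universal constant. Since $Z$ is closed, the same map works on a neighbourhood of $m$. Take a finite cover by such neighbourhoods $\mathcal P_i$, with maps $\phi_i$. Choose continuous functions $\upsilon_i$ on $\mathcal P$ with $\{\upsilon_i\ge0\}\subset\mathcal P_i$ and $\max_i\upsilon_i>0$. Embed $X$ in a Euclidean space, and let $\phi_u$ be the projection to $X$ of $\sum u_i^+\phi_i/\sum u_i^+$, where $u^+=\max(u,0)$. If $(m,x)\in Z$ and $u$ is near $\upsilon(m)$, then $\phi_u$ is constant near $x$.

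Modifying $(J,g)$ by $\phi_u$, with $s=1$, gives a relative structure for small $\delta$. The metric $g$ is constant to second order in normal coordinates, so it changes by $O(\delta)$ in $C^1$.

Now apply the modification to a given relative structure. Since $Z$ is compact, the K\"ahler neighbourhoods have a uniform size. So for small $\delta$, letting $s$ go from $0$ to $1$ gives a homotopy. Once $s=1$, the K\"ahler condition holds whatever the original family is. We may then contract $\tau$ by $m\mapsto\tau((1-s')m+s'm_0)$, make the family constant, and move it along any path of generic pairs. If $\delta$ is small enough, all the metrics remain generic.
\end{proof}

\subsection{Definition and compactness}
Fix a relative structure.

\begin{definition}
The space $\MU$ consists of the ideal connections $(A,\sum n_xx)$ of total charge $\kappa$ such that $A$ is anti-self-dual for $g_{\tau(m)}$, where $m=\frac1{8\pi^2}\tr(F_A\wedge F_A)+\sum n_x\delta_x$. A point of the \emph{Gieseker space} $\MG$ is a point of $\MU$ together with, for each $x$, a submodule of colength $n_x$ of the germs at $x$ of $J_{\tau(m)}$-holomorphic sections of $A$.
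\end{definition}

For $r=1$ this is the topological Hilbert scheme of \cite{Gr1}. By Uhlenbeck's theorem, $\MU$ is a compact metrizable space \cite[\S4.4]{DK}.

All these connections are irreducible. Indeed, a parallel splitting $E_1\oplus E_2$ with ranks $s$ and $r-s$ gives an anti-self-dual class $\xi=rc_1(E_1)-sc_1(E)$. The charges of $E_1$ and $E_2$ are nonnegative, so $-\xi^2\le2rs(r-s)\kappa$, which contradicts genericity. We can thus view $\MG$ as the set of pairs $(t,\ff)$, where $\ff$ is a stable $J_t$-sheaf with $F_A^{0,2}=0$ and $t=\tau(m(\ff))$. This gives its topology.

\begin{proposition}\label{compact}
The map $\MG\to\MU$ is continuous, closed and onto, and $\MG$ is quasi-compact.
\end{proposition}

\begin{proof}
Continuity follows from Proposition \ref{HE}. Take a sequence $(t_i,\ff_i)$ whose image converges to $(A,\sum n_xx)$. Near each $x$ the structures are K\"ahler, and the sheaves $\ff_i$ are holomorphic. In a holomorphic frame of $A$, their operators tend to the trivial one on compact subsets of a punctured ball. Lemma \ref{birk}(ii) gives $(\Psi_i,f_i)\to(1,0)$ on a shell, and hence caps $v_i$.

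Compute the second Chern class of the cap by the Chern--Weil formula, with the connection of $\ff_i$ on an inner ball, and compare with the trivial bundle equipped with $A$ on this ball. The convergence of the measures gives $c_2=n_x+o(1)$. So $v_i\in M(r,n_x)$ for large $i$. By Lemma \ref{cap}(iii) and the properness of $\pi$, a subsequence converges to a point of $\Quot(r,n_x)$. By Lemma \ref{cap}(i), the corresponding subsequence of $\ff_i$ converges to the sheaf defined by $A$ and these points.

Hence $\MG$ is sequentially compact and the map is closed. Its fibres are continuous bijective images of the compact spaces $\prod\Quot(r,n_x)$, so $\MG$ is quasi-compact.
\end{proof}

\subsection{Local charts}\label{charts}
Let $(t_0,\ff_0)\in\MG$, with hull $E_0$ and connection $A_0$. Choose coordinates at its singular points, and let $B(\rho)$ be the union of the closed balls of radius $\rho$. After rescaling, the balls of $B(5)$ are disjoint, lie in the K\"ahler region, and are as small as we wish. We trivialize $E_0$ holomorphically on them.

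After pulling back by a continuous family of diffeomorphisms, $J_t$ is standard on $B(4)$ for $t$ near $t_0$. We identify the $(0,q)$-forms for different $t$ by projection. Let $\db_t$ be the $(0,1)$-part of $A_0$ for $J_t$, and write $\db_0$ for $\db_{t_0}$. Using trace-free endomorphisms of $E_0$ as coefficients, put
\begin{gather*}
\mathfrak g=\{u\in H^{k+1}(X):\db u=0\text{ on }B(1)\},\\
\mathfrak a=\{a\in H^k(X,\Lambda^{0,1}):a=0\text{ on }B(1)\},\qquad
\mathfrak f=\{b\in H^k(X,\Lambda^{0,2}):b=0\text{ on }B(1)\}.
\end{gather*}

The submodules defining $\ff_0$ give a point $v_0$ of $\prod M(r,n_x)$. Let $V$ be a small neighbourhood of $v_0$, on which $1-w\cdot C$ is invertible for $|w|\le8$. Let $\chi$ be a cut-off function equal to $1$ on $B(3)$ and supported in $B(4)$. By (\ref{adhm}), for $v\in V$ and $a\in\mathfrak a$ we can define a sheaf of class $H^k$ by
\[
\ff(t,v,a)=\begin{cases}\ff_v&\text{on }B(1),\\ \db_t+\chi f_v\eta+a&\text{outside }B(1/8).\end{cases}
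\]
We have $\ff(t_0,v_0,0)=\ff_0$. By Proposition \ref{HE}, the nearby sheaves are stable.

We now choose a slice. Let $\mathsf E$ be an extension operator from $B(1)$ to $X$, bounded on all Sobolev spaces, with values supported in $B(2)$. We take it such that the values outside $B(1)$ depend only on the restriction to $Q=\{1/2\le|z|\le1\}$. Let $\mathsf B$ be the Bergman projection of $B(1)$. We recall that $\mathsf B$ is bounded on all Sobolev spaces, and that the solution of $\db u=\alpha$ with $\mathsf Bu=0$ gains half a derivative \cite[Chap.~5--6]{CS}. By (a), the operator $G_0=(\db_0^*\db_0)^{-1}\db_0^*$ is defined. Then
\[
L:\mathfrak a\to\mathfrak g,\qquad La=G_0a-\mathsf E(1-\mathsf B)G_0a,
\]
is a bounded left inverse of $\db_0$. Put
\[
\mathcal S=\{a\in\mathfrak a:La=0,\ \db_0a\in H^k\}.
\]
The elements of $\mathcal S$ are exactly the forms
\begin{equation}\label{slice}
a=\alpha+\db_0\mathsf Eu,\qquad \alpha\in H^{k+1},\quad\db_0^*\alpha=0,\quad\mathsf Bu=0,\quad\db u=-\alpha\text{ on }B(1).
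\end{equation}
Here $\alpha$ is any such form which is $\db$-closed on $B(1)$, and $\db_ta=\db_t\alpha$. We give $\mathcal S$ the $H^{k+1}$ norm of $\alpha$. Then $\mathcal S\subset H^{k+1/2}$, so the inclusion $\mathcal S\to\mathfrak a$ is compact. Since $(\db_0^*,\db_0)$ is elliptic, the operator $\db_0:\mathcal S\to\mathfrak f$ is Fredholm.

\begin{proposition}\label{chart}
There is a neighbourhood $\mathcal N$ of $(t_0,v_0,0)$ in the space of triples $(t,v,a)$, $a\in\mathcal S$, with the following properties.
\begin{enumerate}
\item[(i)] Distinct points of $\mathcal N$ with the same $t$ give non-isomorphic sheaves.
\item[(ii)] A continuous (resp.\ holomorphic) family of sheaves which are integrable on $B(3)$, and which passes through a point of $\mathcal N$, is induced near this point by a continuous (resp.\ holomorphic) map to $\mathcal N$.
\end{enumerate}
\end{proposition}

\begin{proof}
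We first describe the isomorphisms near the identity. For small $u\in\mathfrak g$, apply Lemma \ref{birk}(i) in $H^{k+1}(Q)$ to $(f_v,u|_Q)$, and let $(\gamma,f')$ be the result. Let $\Phi(u,v)$ be the automorphism of determinant one near the identity, defined outside $B(1/2)$ by
\[
\Phi(u,v)^\circ=u+\mathsf E(\gamma^\circ-u).
\]
It equals $\gamma$ on $Q$. By Lemma \ref{cap}, it extends to an isomorphism $\ff(t,v,a)\to\ff(t,v',a')$, where $v'$ is the cap defined by $\gamma$. Moreover $v'$ is close to $v_0$, and $f'=f_{v'}$.

The form $a'\in\mathfrak a$ is a holomorphic function of $(u,f_v,a)$. This function and its derivative are continuous in $t$. At the centre, $\partial a'/\partial u=-\db_0$. By the implicit function theorem, there is a unique small $u$ with $La'=0$.

(i) We prove this for all small $a,a'\in\ker L$. An isomorphism $\Phi:\ff(t,v,a)\to\ff(t,v',a')$ is unitary for the Hermite--Einstein metrics. When both triples tend to the centre, Proposition \ref{HE} and ellipticity show that it subconverges, in $H^{k+1}$ outside $B(1/2)$, to an automorphism of $A_0$. After multiplication by a root of unity, $\Phi$ is therefore close to the identity.

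On $Q$ it transforms $\db+f_v\eta$ into $\db+f_{v'}\eta$, so it belongs to $\mathcal A$. Define $u=(\Pi\Phi)^\circ$ on $B(1)$, and $u=\Phi^\circ-\mathsf E(\Phi^\circ-(\Pi\Phi)^\circ)$ outside. By the uniqueness in Lemma \ref{birk}(i), $\Phi=\Phi(u,v)$. Since $La=La'=0$, we get $u=0$. Thus $\Phi=1$ and $a=a'$, and the two caps $v$ and $v'$ agree.

(ii) Outside $B(1/5)$, the family is given by operators $H^k$-close to $\db_t$. Apply Lemma \ref{birk}(ii) on the shell $1/5\le|z|\le3$, and cut off $\log\Psi$ between the radii $3/2$ and $2$. By Lemma \ref{cap}, this writes the family as $\ff(t,v,a)$, with $a$ small in $\mathfrak a$ and $v$ near $v_0$. Then apply $\Phi(u,v)$ to obtain $La=0$. Both steps preserve continuity and holomorphy.

The gauge transformations used are of class $H^{k+1}$. So the $(0,2)$-curvature, and hence $\db_ta$, has the required dependence on the parameter in $H^k$. The ellipticity of $(\db_0^*,\db_t)$ gives the same for $\alpha$ in $H^{k+1}$. At the given point we recover the given triple, by (i).
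\end{proof}

\section{The complex cobordism class}

\subsection{Trivializations away from the singularities}
To perturb the equation, we need to compare the bundles underlying nearby sheaves, holomorphically and without reference to a chart. In the situation of \S\ref{charts}, let $Y$ be the closure of $X\setminus B(1/2)$.

\begin{lemma}\label{triv}
There is an open set $O$ of pairs $(t,\ff)$, containing $(t_0,\ff_0)$ and defined by a condition on $\ff|_Y$, with the following property. For $(t,\ff)\in O$ there is an isomorphism of bundles $\Gamma:\ff|_Y\to E_0|_Y$, canonical up to a root of unity. It is a holomorphic function of the Cauchy--Riemann operator in $H^k(Y)$, continuous in $t$ together with its derivative. In the interior of $Y$, it has one more derivative than the operator.
\end{lemma}

\begin{proof}
For $1/2\le|z|\le1$, apply the Cauchy--Pompeiu formula on the disc $\zeta\mapsto z+\zeta(-\bar z_2,\bar z_1)$, $|\zeta|\le1$. This disc lies in $Y$, and its boundary lies in $|z|\ge1/\sqrt2$. For fixed $\zeta$, the map in $z$ is real linear and multiplies lengths by $\sqrt{1+|\zeta|^2}$. Minkowski's inequality and interior ellipticity give
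\[
\|u\|_{H^k(Y)}\le C\bigl(\|\db_0u\|_{H^k(Y)}+\|u\|_{L^2(Y)}\bigr).
\]
By Hartogs' theorem and (a), the kernel of $\db_0$ on endomorphisms over $Y$ consists of the constant scalars. So the last term can be dropped modulo these.

Consider the group of automorphisms $\Gamma$ over $Y$ such that $\Gamma$ and $\db_0\Gamma$ are in $H^k(Y)$. Its elements are locally $H^{k+1}$ in the interior. It is therefore independent of $t$, and it acts holomorphically on operators of class $H^k$. By the estimate, the image of $\db_0$ is closed. The implicit function theorem gives, for each operator near $\db_t$, a unique $\Gamma$ near $1$ which transforms it into $\db_t+b$, with $b$ orthogonal in $H^k(Y)$ to this image.

The estimate also shows that an isomorphism between two operators near $\db_t$ is close to a scalar, hence to a root of unity. So $\Gamma$ is canonical on the set $O$ of pairs whose restriction to $Y$ is isomorphic to such an operator. In the interior, the orthogonality condition is an elliptic equation for $\Gamma$, which gives the regularity.
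\end{proof}

\subsection{The thickened equation}
Let $\ff$ be a $J_t$-sheaf, and $\partial$ the $(1,0)$-part of a connection on its hull. Let $\Theta(\ff,\partial)$ be the $(0,2)$-curvature of $\db+\partial$. Adding a $(1,0)$-form $\beta$ to $\partial$ changes $\Theta$ by $\mathsf N_t\beta$, where $\mathsf N_t$ is a complex linear tensor given by the Nijenhuis tensor. So $\partial$ need only be given near the support of $\mathsf N_t$. If $\ff$ is stable, we write $\partial_\ff$ for the $(1,0)$-part of its Hermite--Einstein connection. The instanton equation is $\Theta(\ff,\partial_\ff)=0$.

We use a finite list of data $(O_j,Y_j,\Gamma_j)$ from Lemma \ref{triv}, which cover $\MG$, and the following auxiliary choices.
\begin{enumerate}
\item[--] A partition of unity $\rho_j$ on $\MG$, subordinate to the $O_j$.
\item[--] Finite-dimensional complex spaces $W_j$ of smooth $2$-forms supported in the interior of $Y_j$, with values in the trace-free endomorphisms of the model bundle. We put $W=\bigoplus W_j$.
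\item[--] Continuous functions $\tau_j$ on $\MG$ with $\{\tau_j\ge0\}\subset O_j$.
\end{enumerate}
The sets $O_j$ are inverse images of open subsets of $\MU$, and we take $\rho_j$ and $\tau_j$ to be functions on $\MU$. We add new coordinates $t_j$ to $t$, and the components $\tau_j$ to $\tau$. The enlarged parameter lies in $\R^N$, and we require $(t,\ff)\in O_j$ whenever $t_j\ge0$. For $e=(e_j)\in W$, put
\[
\lambda(t,e,\ff)=\sum_jt_j^+\,\bigl(\Gamma_j^{-1}e_j\Gamma_j\bigr)^{0,2}.
\]
Let $T$ be the space of triples $(t,e,\ff)$, with $\ff$ stable and singular only in the K\"ahler region, such that
\begin{equation}\label{thick}
\Theta(\ff,\partial_\ff)=\lambda(t,e,\ff).
\end{equation}
It contains $\MG$ as the subset where $e=0$ and $t=\tau$. We shall only use a neighbourhood of this subset.

We deform (\ref{thick}) by freezing the connection at a reference point. Let $p=(t,e_p,\ff_p)\in T$ and $\theta\in[0,1]$. Consider the following equation for $(e,\ff)$ near $(e_p,\ff_p)$, with the same $t$:
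\begin{equation}\label{frozen}
\Theta\Bigl(\ff,\ (1-\theta)\,\partial_\ff+\theta\sum_j\rho_j(p)\,\bigl(\Gamma_j(\ff)^{-1}\Gamma_j(\ff_p)\bigr)\cdot\partial_{\ff_p}\Bigr)=\lambda(t,e,\ff).
\end{equation}
It makes sense because the interior of $Y_j$ contains the support of $\mathsf N_t$. It is invariant under isomorphisms of sheaves, and $p$ is a solution for every $\theta$. For $\theta=0$ it is (\ref{thick}). At first we take $p\in\MG$; the $\rho_j$ will be extended to $T$ once $T$ is known to be a manifold.

Call a chart centred at $z\in\MG$ \emph{adapted} if $B(5)$ is disjoint from $Y_j$ for all $j$ with $z\in O_j$. Any sufficiently small chart is adapted. In such a chart, (\ref{frozen}) says on $B(3)$ that $\ff$ is integrable. So Proposition \ref{chart} applies to all nearby solutions.

\begin{lemma}\label{fred}
In an adapted chart, (\ref{frozen}) is an equation $\mathcal H(p,\theta;v,a,e)=0$ with values in $\mathfrak f$, and the following holds.
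\begin{enumerate}
\item[(i)] The map $\mathcal H$ is continuous. It is differentiable in $(a,e)\in\mathcal S\times W$, with Fredholm derivative, continuous in norm with respect to all the variables.
\item[(ii)] For $\theta=1$, it is holomorphic in $(v,a,e)$.
\item[(iii)] Its zeros are smooth, and depend continuously on parameters in the $C^\infty$ topology if they do so in $\mathcal S$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map is the sum of $\db_ta$, of a polynomial of order zero in $a$ and $\chi f_v\eta$, of $\db(\chi f_v\eta)$, and of terms involving $\partial_\ff$ and the $\Gamma_j$. All terms except the first are differentiable maps of $a\in\mathfrak a$ into $H^k$, with strongly continuous derivatives. This follows from Proposition \ref{HE}, Remark \ref{der} and Lemma \ref{triv}, together with the strong continuity of the action of diffeomorphisms on Sobolev spaces. After composition with the compact inclusion $\mathcal S\to\mathfrak a$, these derivatives are compact and continuous in norm. This proves (i).

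For $\theta=1$ the Hermite--Einstein metric of $\ff$ has disappeared, and all remaining terms are holomorphic. This proves (ii).

If $a\in H^l$ is a solution, then $\db_t\alpha\in H^l$ in the notation of (\ref{slice}). So $\alpha\in H^{l+1}$ and $a\in H^{l+1/2}$, with estimates. This proves (iii).
\end{proof}

\begin{lemma}\label{onto}
The auxiliary data can be chosen so that, for all $z\in\MG$ and $\theta\in[0,1]$, the derivative of $\mathcal H$ in $(a,e)$ is onto at the centre of any adapted chart at $z$. Its kernel has real dimension $2(d-2r\sum n_x+\dim_\C W)$.
\end{lemma}

\begin{proof}
Equation (\ref{frozen}) only involves the hull. Let $\mathcal D_{z,\theta}$ be its linearization at $p=z$ with respect to $e$ and to arbitrary variations $\alpha$ of the operator of the hull. We take $\alpha$ and $\db\alpha$ in $H^k$, and the target is $H^k(X,\Lambda^{0,2})$. This operator vanishes on infinitesimal gauge transformations. In an adapted chart containing $z$, it equals $\db\alpha$ on $B(3)$.

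Suppose that the derivative $\mathcal S\oplus W\to\mathfrak f$ is onto at $z$ in some such chart, not necessarily centred at $z$. Since $\db$ can be inverted on balls, $\mathcal D_{z,\theta}$ is then onto. Conversely, suppose that $\mathcal D_{z,\theta}$ is onto and that the chart is centred at $z$. A preimage of an element of $\mathfrak f$ is $\db$-closed on $B(1)$, so by (\ref{slice}) it is gauge equivalent to an element of $\mathcal S$. Hence the derivative in the chart is onto. Its kernel is that of $\mathcal D_{z,\theta}$ modulo gauge, and the index theorem gives the dimension.

It remains to make every $\mathcal D_{z,\theta}$ onto. First fix a finite cover and the functions $\rho_j$. For each $z$ choose an adapted chart. Smooth forms supported outside $B(1)$ are dense in $\mathfrak f$, and $[0,1]$ is compact. So a finite-dimensional space $W_z$ of such forms covers the cokernels for all $\theta$. Transported by the trivialization attached to this chart, it still does so at the points near $z$, by Lemma \ref{fred}(i).

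Take finitely many of these neighbourhoods covering $\MG$, and add the corresponding data to the list, with $\rho_j=0$. Choose the $\tau_j$ so that, at each point, $\tau_j>0$ for one of the neighbourhoods containing it. At $e=0$, adding further spaces $W_j$ preserves surjectivity.
\end{proof}

\subsection{The stable almost-complex structure}

\begin{proof}[Proof of Theorem 1]
Apply the implicit function theorem to $\mathcal H$ for $\theta=0$, with $(t,v)$ as continuous parameters. By Lemmas \ref{fred} and \ref{onto} and Proposition \ref{chart}, a neighbourhood of $z\in\MG$ in $T$ is homeomorphic to an open subset of $\R^N\times V\times\ker$, compatibly with the projection $t$. Replace $T$ by a finite union of such open sets covering $\MG$. It is Hausdorff by Lemma \ref{unique}. So $T$ is a topological manifold of dimension $N+2d+2\dim_\C W$. With Proposition \ref{compact}, this proves (i).

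The measure $m(\ff)$ belongs to $\mathcal P$ on the closed set $\{e=0\}$, and it is continuous there. Extend $\tau(m(\ff))$ and the functions $\tau_j$ to a continuous map $\tilde\tau:T\to\R^N$. Then $\MG$ is the zero set of
\[
\mathfrak s=(t-\tilde\tau,\ e):T\to\R^N\times W .
\]

Extend the partition of unity $\rho_j$ to $T$, and apply the implicit function theorem again, with $(p,\theta,v)$ as parameters. After shrinking $T$, the solutions of (\ref{frozen}) near $p$ form a microbundle over $T\times[0,1]$. For $\theta=0$ it is the vertical tangent microbundle $\mathfrak t$ of the projection $t:T\to\R^N$.

For $\theta=1$ its fibres are complex manifolds, by Lemma \ref{fred}(ii). The changes of charts are continuous and holomorphic on the fibres, by Proposition \ref{chart}(ii). The tangent spaces to the fibres at $p$ thus form a complex vector bundle $\mathcal V$ of rank $d+\dim_\C W$. Patch, with a partition of unity on $T$, local fibrewise maps to $\mathcal V$ whose derivative at $p$ is the identity. This identifies the microbundle for $\theta=1$ with $\mathcal V$. By the homotopy invariance of microbundles \cite{Mi}, $\mathfrak t\simeq\mathcal V$.

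Finally, the projection $t$ is locally a product, so $T$ is a fibrewise Euclidean neighbourhood retract over $\R^N$ \cite{Dd}. There is therefore a continuous map $\varsigma(p,t')\in T$, defined for $t'$ near $t(p)$, lying over $t'$ and with $\varsigma(p,t(p))=p$. The total space of $\varsigma^*\mathfrak t$ is a neighbourhood of the diagonal in $T\times T$. By homotopy invariance in $t'$, the tangent microbundle of $T$ is $\mathfrak t\oplus\R^N$.
\end{proof}

We can now define $\Mt$. By \cite{Mi}, $T$ embeds in a large Euclidean space with a normal microbundle, which is stably inverse to the tangent microbundle. After stabilization it is a vector bundle $\nu$, stably inverse to $\mathcal V$. A neighbourhood of the zero section of $\nu$ is then an open subset of the Euclidean space, and hence a differentiable manifold.

On this manifold, the tautological section of $\nu$ and the map $\mathfrak s$ give a continuous section of $\nu\oplus\R^N\oplus W$, with compact zero set $\MG$. Let $\Mt$ be the zero set of a close smooth approximation which is transverse to zero. It is a closed manifold of dimension $2d$, mapping to an arbitrarily small neighbourhood of $\MG$ in $T$. Its tangent bundle is stably isomorphic to $\mathcal V-W$.

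\subsection{Variation of the relative structure}

\begin{proposition}\label{inv}
The class $[\Mt]\in\Omega^U_{2d}$ is independent of the auxiliary choices, and depends only on the homotopy class of the relative structure.
\end{proposition}

\begin{proof}
Given $T$, the remaining choices (embedding, homotopies of microbundles, extensions, approximation) are unique up to stabilization and concordance. Adding a parameter on which the equation does not depend multiplies $T$ by a vector space, and adds to $\mathfrak s$ a component of degree one in this parameter. This does not change the class.

Now take a homotopy of relative structures, with auxiliary data at both ends. All the preceding arguments allow an additional continuous parameter $s\in[0,1]$, which we treat as a component of $t$ not constrained by $\mathfrak s$. The data at the ends extend to nearby values of $s$, and surjectivity persists there. Complete them by data supported over $(0,1)$, as in Lemma \ref{onto}. At each end, the other data have $\rho_j=0$ and $t_j<0$, so they only add parameters of the kind just considered. We obtain a manifold $T$ with boundary, and from it a stably almost-complex cobordism between the two manifolds $\Mt$.
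\end{proof}

\section{Tautological classes}

\subsection{The universal class}

\begin{lemma}\label{lift}
Let $\ff_p=\operatorname{coker}\varphi_p$ be a continuous family on a ball. Let $s_p$ be holomorphic sections of $\ff_p$ which are continuous in $p$ on a shell surrounding the singularities. Then, on a smaller ball, $s_p$ is the image of a continuous family of holomorphic vectors.
\end{lemma}

\begin{proof}
Choose arbitrary holomorphic lifts $y_p$ on the ball, and smooth lifts $y_p'$ on the shell which are continuous in $p$. On the shell, $y_p=y_p'+\varphi_pc_p$, and $\db c_p$ is continuous in $p$. Put $c_p'=c_p-K\bar Rc_p$. Then $\Pi c_p'$ is holomorphic on the ball, and
\[
c_p-\Pi c'_p=K\bar Rc_p+GDc_p'
\]
is continuous in $p$, since it depends continuously on $\db c_p$. So the holomorphic lifts $y_p-\varphi_p\Pi c'_p$ are continuous on the shell. By the maximum principle they are continuous on the ball.
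\end{proof}

Each chart of $T$ carries a family of sheaves. It defines a module over the continuous functions on the product of the chart with $X$: we take the cokernel of $\varphi$ on the balls, and the sections of the bundle elsewhere. On overlaps of charts, the families are identified by isomorphisms which are unique up to roots of unity and continuous off the singularities. By Lemma \ref{lift}, these isomorphisms lift locally to continuous matrices, so they identify the modules.

We obtain a module on $T\times X$, twisted by a cocycle of $r$-th roots of unity. It has local free resolutions of length one, because $\varphi$ is injective on a dense set. Restrict to a compact neighbourhood of $\MG$. By Serre's theorem on the topological Brauer group, there is a nonzero vector bundle with the same twist. The module is a quotient of a finite sum $\mathcal U_0$ of copies of this bundle. The kernel $\mathcal U_1$ is locally free by Schanuel's lemma, and we put
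\[
\EE=[\mathcal U_0]-[\mathcal U_1].
\]
This class does not depend on the resolution. The $r$-th tensor power of a twisted bundle is untwisted, which defines rational Chern characters.

For $x\in K(X)$, consider the family index of the Dolbeault operator of $J$ coupled to $\EE\otimes x$. It is a twisted class of rank $\chi(E\otimes x)$. If this rank is zero, the roots of unity act trivially on its determinant. This determinant is then an ordinary line bundle $\mathcal L(x)$.

\begin{proof}[Proof of Theorem 2]
The class $\EE$ is defined on the cobordism of Proposition \ref{inv}. So all the integrals depend only on the homotopy class of the relative structure. By Proposition \ref{rel}, this class depends only on the path component of $(J,g)$. If $b^+\ge2$, the generic pairs with $J$ in a given homotopy class form a path-connected set.

By the index theorem for families, $c_1(\mathcal L(x))$ is a combination of slant products of $\ch(\EE)$. The two displayed numbers are integers: the first is a Chern number, and the second is the index of a Dirac operator on $\Mt$.
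\end{proof}

\subsection{Comparison with Donaldson's polynomials}

\begin{proof}[Proof of Theorem 3(i)]
We recall the definition from \cite[\S9.2]{DK} and \cite[\S2]{KM}. Represent the classes by surfaces with neighbourhoods $U_i$, no three of which meet. Represent $2\mu(\Sigma_i)$ by the zero set $V_i$ of a section of a line bundle over the irreducible $W^{1,8}$ connections on $U_i$. There are no flat connections, since $X$ is simply connected and $w_2(\operatorname{ad}E)\ne0$.

Let $\tilde V_i$ be the closed set of ideal connections which belong to $V_i$, are reducible on $U_i$, or have an ideal point in $\overline U_i$. Irreducible instantons on $X$ stay irreducible on $U_i$. For a sufficiently general metric $g$ and general sections, a dimension count shows that the ideal $g$-instantons in $\bigcap\tilde V_i$ form a finite set of transverse points in the top stratum. Their signed count is $2^d$ times Donaldson's polynomial.

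Choose the relative structure with $g_t$ close to $g$ in $C^1$, and put $g_{t,s}=(1-s)g+sg_t$. The interior estimates in Coulomb gauge, up to $W^{2,8}$, use one derivative of the metric. So Uhlenbeck's compactness theorem holds, with local convergence in $W^{1,8}$, for metrics converging to $g$ in $C^1$. It follows that, if $g_t$ is close enough to $g$, all ideal $g_{t,s}$-instantons in $\bigcap\tilde V_i$ lie in the top stratum. Hence the system
\[
F_A^{+}=0\ \text{ for }g_{t,s},\qquad t=\tau(m),\qquad A\in\textstyle\bigcap V_i
\]
is a homotopy of Fredholm problems of index zero, with compact solution set. Its degree is independent of $s$. For $s=0$, it is the signed count above.

On $T$, the class $2\mu(\Sigma_i)$ lifts to a class with support in $\tilde V_i$, given by the section defining $V_i$. So $2^d\int_{\Mt}\prod\mu(\Sigma_i)$ is localized near $\MG\cap\bigcap\tilde V_i$, where the sheaves are bundles. There $T$ is the space of unitary connections with $\Lambda F_A=0$ and $F_A^{0,2}=\lambda$. This is a finite-dimensional reduction of the system for $s=1$, so the integral is its degree.

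On this locus, the homotopy in $\theta$ changes the linearized equation by compact terms into a complex linear one. The orientation of $\mathcal V$ is therefore the one obtained by deforming $(d_A^*,d_A^+)$ to $(\db_A^*,\db_A)$, which is the orientation given by $J$.
\end{proof}

\subsection{Comparison with the algebraic case}

\begin{proof}[Proof of Theorem 3(ii)]
Take the Chern connection on $\det E$ and the constant relative structure. By genericity and Bogomolov's inequality, semistable sheaves are slope stable. A torsion-free sheaf is slope stable if and only if its double dual is. By \cite{Do85}, $\mathfrak M$ and $\MG$ thus have the same points. The local universal families give a continuous bijection from the compact space $\mathfrak M$ to the Hausdorff space $\MG$, which is a homeomorphism. It identifies $\EE$ with the class of the universal sheaf.

Here $\mathsf N_t=0$, so (\ref{frozen}) does not depend on $\theta$. The fibres $T_t$ are complex manifolds with tangent bundle $\mathcal V$. In a chart, the analytic subspace $Z_0=\{e=0\}$ of $T_t$ is defined by $\Theta=0$ and does not depend on $t$. It is homeomorphic to an open subset of $\mathfrak M$, so it has the expected dimension $d$ and is a complete intersection.

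At locally free unobstructed sheaves, $e$ vanishes transversally, by the usual Kuranishi theory. So $Z_0$ is generically reduced, hence reduced. Its holomorphic family of integrable operators defines a holomorphic map $Z_0\to\mathfrak M$ (see \cite{My}). This map is a homeomorphism onto an open subset of a normal space, so it is an isomorphism onto this subset.

The Euler class of $\mathfrak s$ defines a class in $H_{2d}(\mathfrak M)$, with multiplicity one at the general points of each component. It is therefore the fundamental class. This is also the algebraic virtual class, since $\mathfrak M$ has the expected dimension.

It remains to compare the tangent bundles. Embed $\mathfrak M$ in a smooth variety $\mathfrak A$, with normal bundle $N_{\mathfrak M/\mathfrak A}$. In the expected dimension, the virtual tangent complex is $[T\mathfrak A|_{\mathfrak M}\to N_{\mathfrak M/\mathfrak A}]$. Extend the embedding holomorphically to the charts of $T_t$, in a way independent of $t$. This gives local morphisms of complexes
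\[
[\mathcal V\xrightarrow{\,de\,}W]\longrightarrow[T\mathfrak A|_{\mathfrak M}\to N_{\mathfrak M/\mathfrak A}].
\]
At each point, they all induce the identity on the tangent and obstruction spaces of the complete intersection $\mathfrak M$. A partition of unity therefore gives a global morphism which is a quasi-isomorphism on every fibre. So $\mathcal V-W$ is the virtual tangent bundle in the topological $K$-theory of $\mathfrak M$, and the integrals agree.
\end{proof}

\begin{remark}
If $x$ has rank zero and $\chi(E\otimes x)=0$, then $c_1(\mathcal L(x))=-\mu(\Sigma)$, where $\Sigma$ is dual to $c_1(x)$. In the setting of Theorem 3(i), Donaldson's polynomial is thus, up to sign, $d!$ times the coefficient of $q^d$ in the integer-valued polynomial $q\mapsto\int_{\Mt}e^{qc_1(\mathcal L(x))}\td(\Mt)$. Theorem 2 also covers the classes $x$ of nonzero rank, whose line bundles in general do not come from the Uhlenbeck space (compare \cite[\S1.3]{GNY}).

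We have not treated the case where reducible instantons are unavoidable, nor the comparison with algebraic virtual classes in excess dimension. We also do not prove here that the generating series of these invariants are those predicted in \cite{VW} and \cite{KMMTZ}.
\end{remark}

\end{document}
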